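\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,xcolor}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\definecolor{darkred}{rgb}{0.7,0,0}
\newcommand{\defn}[1]{\emph{\color{darkred}#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\case}[1]{\smallskip\noindent\textbf{Case #1.}}

\title{\bf Crystal Analysis of $V_\rho\otimes V_\rho$:\\ Kostant's Conjecture in the Classical Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

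\maketitle

\begin{abstract}
Kostant conjectured that the irreducible module $V_\lambda$ of a simple Lie algebra occurs in $V_\rho\otimes V_\rho$, or equivalently in the exterior algebra of the adjoint representation, whenever $\lambda\leqslant 2\rho$. Berenstein and Zelevinsky proved this in type $A$. We prove it in types $B$, $C$ and $D$, in every rank. The main tool is a family of type $A$ crystals inside the crystal of $V_\rho$, which supplies highest weight elements for the whole Lie algebra.
\end{abstract}

\section{Introduction}

Let $\g$ be a complex simple Lie algebra and let $\rho$ be half the sum of its positive roots. Kostant~\cite{Kostant} showed that $\bigwedge\g$ is a direct sum of $2^{\operatorname{rank}\g}$ copies of $V_\rho\otimes V_\rho$. Each irreducible summand $V_\lambda$ satisfies $\lambda\leqslant 2\rho$, meaning that $2\rho-\lambda$ is a sum of positive roots. He conjectured the converse (see~\cite{BZ,CKM}): for every dominant integral weight $\lambda$,
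\begin{equation}
\label{eq.conj}
 \lambda\leqslant 2\rho \quad\Longrightarrow\quad V_\lambda\subset V_\rho\otimes V_\rho .
\end{equation}
Berenstein and Zelevinsky~\cite{BZ} proved this in type $A$. Chiriv\`i, Kumar and Maffei~\cite{CKM} obtained $V_{d\lambda}\subset V_{d\rho}\otimes V_{d\rho}$ in all types, where $d$ is any saturation factor of $\g$. By the theorem of Knutson and Tao~\cite{KT}, this gives a second proof in type $A$. Boysal~\cite{Boysal} studied the vertices of the polytope of dominant weights below $2\rho$, and Di Trani~\cite{DiTrani} proved~\eqref{eq.conj} in types $B$, $C$ and $D$ for weights satisfying additional coordinatewise bounds. In type $D$, the conjecture would also follow from the saturation property, which we do not use. In types $B$ and $C$ saturation is false, so the factor $d$ cannot be removed in this way. To our knowledge, the conjecture has remained open in these types.

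Crystals turn tensor product multiplicities into counts of highest weight elements. Hawkes, Paramonov and Schilling~\cite{HPS} studied type $C$ Stanley symmetric functions by finding a type $A$ crystal structure on the underlying objects. They reduced the computation to highest weight elements among primed tableaux. In this paper, we study the crystal of $V_\rho$. We locate type $A$ crystals inside it, and give a criterion for the resulting highest weight elements to be annihilated by the remaining raising operator. In type $C$, some of these elements can be counted using the primed tableaux of~\cite{HPS} (see Corollary~\ref{cor.primed}). Together with an operation that inserts parts into $\lambda$, the criterion proves~\eqref{eq.conj} for all classical Lie algebras (see Corollary~\ref{cor.main}). We do not treat the five exceptional types.

Section~\ref{sec.background} fixes notation and recalls the type $A$ results that we need. The crystal embedding is constructed in Section~\ref{sec.embedding}, whose main result is Theorem~\ref{thm.levi}. Section~\ref{sec.parts} describes the insertion of parts. The conjecture is established in Section~\ref{sec.main}, as Theorem~\ref{thm.B} for type $B$ and Theorem~\ref{thm.CD} for types $C$ and $D$. Appendices~\ref{app.union} and~\ref{app.CD} contain the proofs of Proposition~\ref{prop.union} and Theorem~\ref{thm.CD}.

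\section{Background}
\label{sec.background}

\subsection{Weights of the classical Lie algebras}

Let $\g$ be of type $B_n$, $C_n$ or $D_n$, with $n\geqslant 2$ in type $D$. We write weights in the orthonormal basis $\epsilon_1,\ldots,\epsilon_n$. The simple roots are $\alpha_i=\epsilon_i-\epsilon_{i+1}$ for $i<n$, together with $\alpha_n$ from the following table.
\[
\begin{array}{c|ccc}
 & B_n & C_n & D_n\\ \hline
 \alpha_n & \epsilon_n & 2\epsilon_n & \epsilon_{n-1}+\epsilon_n\\
 \rho_i & n-i+\tfrac12 & n-i+1 & n-i
\end{array}
\]
The fundamental weights are denoted by $\omega_i$. Let $\g^{(m)}$ be the algebra of the same type and of rank $m$. Its weight $\rho^{(m)}$ consists of the last $m$ coordinates of $\rho$. In rank zero, all statements below are understood to be trivial. We write $1^r$ for $\epsilon_1+\cdots+\epsilon_r$, and we set $\lambda_{\leqslant k}=(\lambda_1,\ldots,\lambda_k)$ and $\lambda_{>k}=(\lambda_{k+1},\ldots,\lambda_n)$.

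For a partition $\lambda$ with at most $n$ parts, put
\[
 \delta_i=2\rho_i-\lambda_i,\qquad d_j=\delta_1+\cdots+\delta_j .
\]
We call $d_1,\ldots,d_n$ the \defn{deficits} of $\lambda$. The partition is \defn{admissible} if all deficits are nonnegative and, in types $C$ and $D$, its size $|\lambda|$ is even. In these two types $\delta_i\equiv\lambda_i\pmod 2$, so the last condition says that $d_n$ is even.

A partition satisfies $\lambda\leqslant 2\rho$ exactly when it is admissible. Indeed, the coefficient of $\alpha_j$ in $2\rho-\lambda$ is $d_j$, with the following exceptions: it is $d_n/2$ for $j=n$ in types $C$ and $D$, and it is $\lambda_n+d_n/2$ for $j=n-1$ in type $D$. Every dominant weight $\lambda\leqslant 2\rho$ is a partition, except that $\lambda_n$ may be negative in type $D$. The diagram automorphism changes the sign of $\lambda_n$ and fixes $\rho$. Hence it suffices to prove~\eqref{eq.conj} for admissible partitions.

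Since $\lambda$ is weakly decreasing, we have
\begin{equation}
\label{eq.slope}
 \delta_{i+1}\geqslant\delta_i-2,\qquad\text{with equality if and only if }\lambda_i=\lambda_{i+1}.
\end{equation}

\begin{lemma}
\label{lem.thin}
Let $p<k$. If $d_k\leqslant d_p$, then $\delta_p\leqslant k-p+1$. If $d_k<d_p$, then $\delta_p\leqslant k-p$.
\end{lemma}

\begin{proof}
Summing~\eqref{eq.slope} gives $d_k-d_p\geqslant (k-p)\bigl(\delta_p-(k-p+1)\bigr)$.
\end{proof}

\subsection{Crystals and Levi subalgebras}

Let $\B_\nu$ be the crystal of $V_\nu$, with highest weight element $u_\nu$, operators $e_i,f_i$ and string lengths $\varepsilon_i,\varphi_i$. We use the tensor product convention of Kashiwara~\cite{Kashiwara}, in which
\begin{equation}
\label{eq.tensor}
 \varepsilon_i(a\otimes b)=0 \iff \varepsilon_i(a)=0 \text{ and } \varepsilon_i(b)\leqslant\langle\wt(a),\alpha_i^\vee\rangle .
\end{equation}
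The multiplicity $m(\lambda;\mu,\nu)$ of $V_\lambda$ in $V_\mu\otimes V_\nu$ is the number of highest weight elements of weight $\lambda$ in $\B_\mu\otimes\B_\nu$. All of these have the form $u_\mu\otimes b$.

Fix a node $k$, and let $L$ be the \defn{Levi subalgebra} obtained by deleting it. We denote its irreducible modules by $V^L_\lambda$ and its multiplicities by $m^L$. Unless $k=n-1$ in type $D$, we have $L=\gl_k\oplus\g^{(n-k)}$. An element of a crystal is \defn{$L$-highest} if $e_i$ annihilates it for all $i\neq k$.

The elements of $\B_\nu$ reached from $u_\nu$ by the $f_i$ with $i\neq k$ form the crystal $\B^L_\nu$ of $V^L_\nu$. For weight reasons, $e_k$ annihilates all of them. By~\eqref{eq.tensor}, it follows for dominant $\mu$ and $\nu$ that
\begin{equation}
\label{eq.face}
 V^L_\lambda\subset V^L_\mu\otimes V^L_\nu\quad\Longrightarrow\quad V_\lambda\subset V_\mu\otimes V_\nu .
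\end{equation}

We also need the well-known \defn{semigroup property}.

\begin{lemma}
\label{lem.semigroup}
Let $H'\subset H$ be connected reductive groups. Consider the pairs of dominant weights $(\kappa,\kappa')$ such that the irreducible $H'$-module of highest weight $\kappa'$ occurs in the irreducible $H$-module of highest weight $\kappa$. The set of these pairs is closed under addition. In particular, so is the set of triples $(\mu,\nu;\lambda)$ with $V_\lambda\subset V_\mu\otimes V_\nu$.
\end{lemma}

\begin{proof}
The sum of all irreducible $H$-modules is a domain under the Cartan product, since it is the ring of functions on the quotient of $H$ by a maximal unipotent subgroup. So a product of two $H'$-highest weight vectors is again one. For the last claim, embed a group diagonally in its square.
\end{proof}

\subsection{Type $A$ and primed tableaux}

Write $U_\zeta$ for the irreducible $\gl_k$-module of highest weight $\zeta$. We write $\zeta\trianglelefteq\eta$ if $\eta-\zeta$ is a sum of positive roots of $\gl_k$. A \defn{staircase} is a weight of the form $(b+k-1,\ldots,b+1,b)$.

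\begin{theorem}[\cite{BZ}]
\label{thm.BZ}
Let $\beta$ be a staircase and let $\zeta\trianglelefteq 2\beta$ be dominant. Then $U_\zeta\subset U_\beta\otimes U_\beta$.
\end{theorem}

For $\sigma=(k-1,\ldots,1,0)$, the character of $U_\sigma\otimes U_\sigma$ is the Schur $P$-polynomial $P_{2\sigma}(x_1,\ldots,x_k)$; see~\cite[Chapter III]{Macdonald}. Thus $U_\sigma\otimes U_\sigma$ has as its crystal the crystal of primed tableaux of shape $2\sigma$ on $k$ letters constructed in~\cite{HPS}. By~\cite[Section 4]{HPS}, the multiplicity of $U_\zeta$ is the number $h_{2\sigma,\zeta}$ of such tableaux of weight $\zeta$ whose reading word is Yamanouchi. Theorem~\ref{thm.BZ} says that $h_{2\sigma,\zeta}>0$ for all dominant $\zeta\trianglelefteq2\sigma$.

\section{Crystal embedding}
\label{sec.embedding}

In this section $\g$ is of type $C$ or $D$, and $L$ is the Levi subalgebra at a node $k$. The implication~\eqref{eq.face} only reaches weights $\lambda$ for which $\alpha_k$ does not appear in $\mu+\nu-\lambda$. To go further, we split off one copy of $\omega_k$ from $\nu$. The following lemma is an elementary instance of standard monomial theory (compare~\cite{Littelmann}).

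\begin{lemma}
\label{lem.cartan}
Suppose that $\nu-\omega_k$ is dominant. Then $\B_{\omega_k}\otimes\B^L_{\nu-\omega_k}$ is contained in the connected component of $u_{\omega_k}\otimes u_{\nu-\omega_k}$, which is isomorphic to $\B_\nu$.
\end{lemma}

\begin{proof}
The set $\B^L_{\nu-\omega_k}\cup\{\mathbf 0\}$ is stable under every $e_i$. Hence raising an element of $\B_{\omega_k}\otimes\B^L_{\nu-\omega_k}$ to a highest weight element yields $u_{\omega_k}\otimes b$ with $b\in\B^L_{\nu-\omega_k}$. By~\eqref{eq.tensor}, $\varepsilon_i(b)=0$ for all $i\neq k$. Therefore $b=u_{\nu-\omega_k}$.
\end{proof}

Let $\gamma$ be an $L$-dominant weight in the Weyl group orbit of $\omega_k$. For $i\neq k$, the weight $\gamma+\alpha_i$ is longer than $\gamma$, so it is not a weight of $V_{\omega_k}$. Thus the element of weight $\gamma$ is $L$-highest, and it generates a copy $\B^L_\gamma\subset\B_{\omega_k}$ of the crystal of $V^L_\gamma$. By Lemma~\ref{lem.cartan}, we obtain an embedding
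\begin{equation}
\label{eq.embedding}
 \B^L_\gamma\otimes\B^L_{\nu-\omega_k}\hookrightarrow\B_\nu .
\end{equation}
For $k=n$, the left-hand side is a type $A$ crystal.

\begin{theorem}
\label{thm.levi}
Suppose that $\mu-\omega_k$ and $\nu-\omega_k$ are dominant, and let $\gamma$ be as above. Then
\[
 m(\lambda;\mu,\nu)\;\geqslant\;\sum_{\tau}m^L(\mu+\tau;\mu,\gamma)\;m^L(\lambda;\mu+\tau,\nu-\omega_k),
\]
where $\tau$ runs over the weights of $V^L_\gamma$ such that $\mu+\tau$ is $L$-dominant and
\begin{equation}
\label{eq.tau}
 \langle\tau,\alpha_k^\vee\rangle\geqslant-1 .
\end{equation}
For $k=n$, condition~\eqref{eq.tau} always holds.
\end{theorem}

\begin{proof}
The sum counts the $L$-highest elements $u_\mu\otimes b_1\otimes b_2$ of weight $\lambda$ such that $b_1\in\B^L_\gamma$, $b_2\in\B^L_{\nu-\omega_k}$, and $\tau=\wt(b_1)$ satisfies~\eqref{eq.tau}. By~\eqref{eq.embedding}, these are distinct elements of $\B_\mu\otimes\B_\nu$. It remains to show that $e_k$ annihilates them.

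Every weight of $V_{\omega_k}$ pairs with $\alpha_k^\vee$ to at most $2$ in absolute value, so $\varepsilon_k(b_1)+\varphi_k(b_1)\leqslant 2$. If $\varepsilon_k(b_1)=2$, then $\langle\tau,\alpha_k^\vee\rangle=-2$, which is excluded. Hence $\varepsilon_k(b_1)\leqslant1\leqslant\langle\mu,\alpha_k^\vee\rangle$, and so $\varepsilon_k(u_\mu\otimes b_1)=0$. As $\varepsilon_k(b_2)=0$, a second use of~\eqref{eq.tensor} proves the inequality.

Finally, the weights of $V_{\omega_n}$ pair with $\alpha_n^\vee$ to $0$ or $\pm1$ in both types.
\end{proof}

In type $C$, this bounds the multiplicities from below in terms of primed tableaux and the Littlewood--Richardson coefficients $c^\zeta_{\lambda\pi}$.

\begin{corollary}
\label{cor.primed}
Let $\g$ be of type $C_n$ and $\sigma=(n-1,\ldots,1,0)$. If $|\lambda|=n(n+1)-2s$ with $0\leqslant s\leqslant n$, then
\[
 m(\lambda;\rho,\rho)\geqslant\sum_\zeta h_{2\sigma,\zeta}\;c^{\,\zeta+(2^n)}_{\lambda,\,(2^s)},
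\]
where $\zeta$ runs over the partitions with at most $n$ parts.
\end{corollary}

\begin{proof}
Take $k=n$ and $\gamma=(1^{n-s},(-1)^s)$. Then $U_\gamma\otimes U_{\rho-\omega_n}\cong U^*_{(2^s)}\otimes U_\rho$. Since $\rho=\sigma+1^n$, the sum in Theorem~\ref{thm.levi} is the one displayed.
\end{proof}

\begin{example}
In type $C_2$, there is one highest weight primed tableau of shape $(2)$ for each of the weights $(2,0)$ and $(1,1)$. The partition $(3,1)$ arises from each of $(4,2)$ and $(3,3)$ by removing a horizontal strip of size two. Hence $V_{(3,1)}$ occurs at least twice in $V_\rho\otimes V_\rho$.
\end{example}

\begin{corollary}
\label{cor.spin}
Let $\g$ be of type $D_n$, let $\beta$ be a partition with $\beta_{n-1}>\beta_n=0$, and let $r\leqslant n$ be even. If $\lambda$ is a partition with $U_{\lambda+1^r}\subset U_\beta\otimes U_\beta$, then $V_\lambda\subset V_\beta\otimes V_\beta$.
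\end{corollary}

\begin{proof}
Take $k=n$ and $\gamma=\bigl((\frac12)^{n-r},(-\frac12)^r\bigr)$. The weight $\beta-\omega_n$ is dominant, and $U_\gamma\otimes U_{\beta-\omega_n}\cong U^*_{1^r}\otimes U_\beta$. Since $U_\lambda\subset U_{\lambda+1^r}\otimes U_{1^r}^*$, the sum in Theorem~\ref{thm.levi} is positive.
\end{proof}

\section{Inserting parts}
\label{sec.parts}

The weights of $V_{\omega_k}$ are bounded, so Theorem~\ref{thm.levi} is useful when some deficit is small. For the remaining weights we lower the rank by removing parts of $\lambda$.

The \defn{union} $\lambda\cup\kappa$ of two partitions is obtained by sorting their parts together. On conjugate partitions it is addition: $(\lambda\cup\kappa)^\top=\lambda^\top+\kappa^\top$.

Let $K_N$ be one of the families $GL_N$, $Sp_N$ or $O_N$, with $N$ even for the last two. The irreducible representations $E^N_\lambda$ (polynomial ones for $GL_N$) are indexed by the partitions with
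\[
 \lambda_1^\top\leqslant N,\qquad \lambda_1^\top\leqslant N/2,\qquad \lambda_1^\top+\lambda_2^\top\leqslant N,
\]
respectively.

\begin{proposition}
\label{prop.union}
If $E^N_\lambda\subset E^N_\mu\otimes E^N_\nu$ and $E^M_{\tilde\lambda}\subset E^M_{\tilde\mu}\otimes E^M_{\tilde\nu}$, then
\[
 E^{N+M}_{\lambda\cup\tilde\lambda}\subset E^{N+M}_{\mu\cup\tilde\mu}\otimes E^{N+M}_{\nu\cup\tilde\nu}.
\]
\end{proposition}

This is a direct consequence of skew Howe duality, and we claim no novelty for it. A proof is given in Appendix~\ref{app.union}.

To pass between $O_{2n}$ and its Lie algebra, we recall the following facts from~\cite{GW}. Let $\lambda$ have $\ell\leqslant n$ nonzero parts. Its \defn{associate} $\lambda^\dagger$ is obtained by giving the first column the length $2n-\ell$. The irreducible $O_{2n}$-modules whose restriction contains $V_\lambda$ are $E^{2n}_\lambda$ and $E^{2n}_{\lambda^\dagger}$. If $\ell<n$, both restrict to $V_\lambda$. If $\ell=n$, then $\lambda^\dagger=\lambda$.

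\begin{corollary}
\label{cor.insert}
Let $\g$ be of type $C_n$ or $D_n$, and let $r\in\{1,2\}$, with $r\leqslant n$ in type $C$ and $r\leqslant n-2$ in type $D$. Let $\kappa$, $\zeta$ and $\beta$ be partitions such that:
\begin{enumerate}
\item $V_\kappa\subset V_{\rho^{(n-r)}}\otimes V_{\rho^{(n-r)}}$ for $\g^{(n-r)}$;
\item $U_\zeta\subset U_\beta\otimes U_\beta$ for $\gl_r$;
\item $\zeta$ has exactly $r$ nonzero parts, and $\beta_1\leqslant\rho_r$.
\end{enumerate}
Then $V_{\kappa\cup\zeta}\subset V_\rho\otimes V_\rho$.
\end{corollary}

\begin{proof}
Set $\mu=\rho^{(n-r)}\cup\beta$. We first show that $V_{\kappa\cup\zeta}\subset V_\mu\otimes V_\mu$. By~\eqref{eq.face}, we have $V_\zeta\subset V_\beta\otimes V_\beta$ for $\g^{(r)}$; for $\mathfrak{so}_2=\gl_1$ this is just the hypothesis. In type $C$, the claim now follows from Proposition~\ref{prop.union}.

In type $D$, we have $\zeta^\dagger=\zeta$, so $E_\zeta\subset E_\beta\otimes E_\beta$ for $O_{2r}$. Moreover, the tensor square of $E_{\rho^{(n-r)}}$ contains $E_\kappa$ or $E_{\kappa^\dagger}$. Comparing first columns gives $\kappa^\dagger\cup\zeta=(\kappa\cup\zeta)^\dagger$. By Proposition~\ref{prop.union}, the module $E_\mu\otimes E_\mu$ contains $E_{\kappa\cup\zeta}$ or its associate. Since $\mu_n=0$, restriction proves the claim.

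The parts of $\beta$ lie between $0$ and $\rho_r$. Hence consecutive parts of $\mu$ differ by at most one, and $\mu_n\leqslant\rho_n$. So $\xi=\rho-\mu$ is a partition, with $\xi_n=0$ in type $D$. In particular, $V_\xi$ is self-dual. Adding the triple $(\xi,\xi;0)$ to $(\mu,\mu;\kappa\cup\zeta)$ by Lemma~\ref{lem.semigroup} completes the proof.
\end{proof}

\begin{example}
In type $C_3$, take $\kappa=(2,2)$, $\zeta=(2)$ and $\beta=(1)$. Then $\mu=(2,1,1)$ and $\xi=(1,1,0)$. So the occurrence of $V_{(2,2)}$ in rank two implies that of $V_{(2,2,2)}$ in rank three.
\end{example}

\section{Components of $V_\rho\otimes V_\rho$}
\label{sec.main}

We begin with type $B$, where the spin representation allows a correction by one box in each row.

\begin{theorem}
\label{thm.B}
In type $B_n$, we have $V_\lambda\subset V_\rho\otimes V_\rho$ for every admissible partition $\lambda$.
\end{theorem}

\begin{proof}
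Write $V^C_\eta$ for the irreducible modules of type $C$, and put $\sigma=(n-1,\ldots,1,0)$. Then $\rho=\sigma+\omega_n$, and $\rho+\omega_n$ is the half sum of positive roots of type $C_n$. The two Weyl groups agree, so the Weyl character formula gives the classical identity
\[
 \ch V_{\eta+\omega_n}=\ch V_{\omega_n}\cdot\ch V^C_\eta
\]
for every partition $\eta$. Consequently
\[
 V_\rho\otimes V_\rho\cong\bigoplus_\eta\bigl(V_{\omega_n}\otimes V_{\eta+\omega_n}\bigr)^{\oplus m_\eta},
\]
where $m_\eta$ is the multiplicity of $V^C_\eta$ in $V^C_\sigma\otimes V^C_\sigma$. As $V_{\omega_n}$ is minuscule, $V_{\omega_n}\otimes V_{\eta+\omega_n}$ contains $V_\lambda$ whenever $\lambda-\eta\in\{0,1\}^n$. It is therefore enough to find a partition $\eta$ with $m_\eta>0$ and $\lambda-\eta\in\{0,1\}^n$.

We construct $\eta$ by induction on $n$. Choose $k$ for which $t=d_k$ is minimal. The deficits of $\lambda_{>k}$ in rank $n-k$ are $d_j-t\geqslant0$ for $j>k$. Induction provides a suitable partition $\eta^-$ for $\lambda_{>k}$.

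Next we find $\eta^+$ with $\lambda_{\leqslant k}-\eta^+\in\{0,1\}^k$ such that $V^C_{\eta^+}$ occurs in the tensor square of $V^C_{\sigma_{\leqslant k}}$ for $Sp_{2k}$.

If $k=1$, let $\eta^+=(2\lfloor\lambda_1/2\rfloor)$. This is even and at most $2(n-1)$, so the Clebsch--Gordan rule applies.

If $k\geqslant2$, Lemma~\ref{lem.thin} gives $t\leqslant d_1\leqslant k$. Let $\eta^+=\lambda_{\leqslant k}-1^k+1^t$. This sequence is weakly decreasing, and
\[
 \sum_{i\leqslant j}(2\sigma_i-\eta^+_i)=d_j-\min(j,t)\geqslant0\qquad(j\leqslant k),
\]
with equality for $j=k$. Thus $\eta^+\trianglelefteq2\sigma_{\leqslant k}$, and in particular $\eta^+$ is a partition. Theorem~\ref{thm.BZ} and~\eqref{eq.face} give the required occurrence.

By Proposition~\ref{prop.union}, the partition $\eta=\eta^+\cup\eta^-$ has $m_\eta>0$. The concatenation of $\eta^+$ and $\eta^-$ lies coordinatewise between $\lambda-1^n$ and $\lambda$. Both bounds are weakly decreasing, so the same holds after sorting.
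\end{proof}

\begin{example}
For $\lambda=(3,3,2)$ in type $B_3$, the deficits are $(2,2,1)$. Hence $k=3$, $t=1$ and $\eta=(3,2,1)\trianglelefteq(4,2,0)$.
\end{example}

In types $C$ and $D$, the parity condition must be preserved when the rank is lowered. Theorem~\ref{thm.levi} allows us to pass a single box from the first $k$ rows to the others.

\begin{theorem}
\label{thm.CD}
In types $C_n$ and $D_n$, we have $V_\lambda\subset V_\rho\otimes V_\rho$ for every admissible partition $\lambda$.
\end{theorem}

The proof is an induction with several cases, and is carried out in Appendix~\ref{app.CD}.

\begin{example}
For $\lambda=(5,5,5,1)$ in type $C_4$, the deficits are $(3,4,3,4)$. We apply Theorem~\ref{thm.levi} with $k=3$ and $\gamma=(1,0,-1,1)$. The first three rows come from
\[
 (5,5,5)+(2,1,0)=(7,6,5)\trianglelefteq(8,6,4).
\]
For the last row we take $\tau_4=-1$, which ensures~\eqref{eq.tau}, and use $V_{(1)}\subset V_{(0)}\otimes V_{(1)}$.
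\end{example}

Combining Theorems~\ref{thm.BZ}, \ref{thm.B} and~\ref{thm.CD} with Kostant's description of $\bigwedge\g$, we arrive at our main result.

\begin{corollary}
\label{cor.main}
Let $\g$ be a simple Lie algebra of type $A$, $B$, $C$ or $D$, and let $\lambda$ be a dominant integral weight. The following are equivalent:
\begin{enumerate}
\item $\lambda\leqslant2\rho$;
\item $V_\lambda$ occurs in $V_\rho\otimes V_\rho$;
\item $V_\lambda$ occurs in $\bigwedge\g$.
\end{enumerate}
\end{corollary}

\section{Outlook}

Several questions remain. The exceptional types form a finite problem, but it would be desirable to have one proof for all types. Lemma~\ref{lem.cartan} holds for any root system, whereas the insertion of parts is special to the classical groups. One could also try to turn the lower bound of Corollary~\ref{cor.primed} into an exact rule in terms of primed tableaux. Finally, our argument does not keep track of the degrees in which $V_\lambda$ occurs in $\bigwedge\g$, and it would be interesting to read them off from the crystal.

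\appendix

\section{Proof of Proposition~\ref{prop.union}}
\label{app.union}

For $GL_N$, conjugate all three partitions in the Littlewood--Richardson coefficient, apply Lemma~\ref{lem.semigroup}, and conjugate back.

Now let $K_N=Sp_N$ or $O_N$. Put $\mathfrak h_m=\mathfrak{sp}_{2m}$ or $\mathfrak{so}_{2m}$, respectively, and write $W(\cdot)$ for its irreducible modules. Skew Howe duality~\cite[Section 3.8]{Howe} states that, as a module for $K_N$ and $\mathfrak h_m$,
\[
 \textstyle\bigwedge(\mathbb C^N\otimes\mathbb C^m)\cong\displaystyle\bigoplus_{\lambda_1\leqslant m}E^N_\lambda\otimes W\bigl(\lambda^{[N,m]}\bigr),
 \qquad
 \lambda^{[N,m]}=\Bigl(\tfrac N2-\lambda^\top_m,\ldots,\tfrac N2-\lambda^\top_1\Bigr).
\]
Choose $m\geqslant2$ larger than all parts of the six partitions. The isomorphism
\[
 \textstyle\bigwedge(\mathbb C^N\otimes\mathbb C^{2m})\cong\bigwedge(\mathbb C^N\otimes\mathbb C^m)\otimes\bigwedge(\mathbb C^N\otimes\mathbb C^m)
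\]
is compatible with $K_N$ and with $\mathfrak h_m\oplus\mathfrak h_m\subset\mathfrak h_{2m}$. Taking the multiplicity space of $E^N_\lambda$ on both sides shows that
\[
 E^N_\lambda\subset E^N_\mu\otimes E^N_\nu
 \iff
 W\bigl(\mu^{[N,m]}\bigr)\boxtimes W\bigl(\nu^{[N,m]}\bigr)\subset W\bigl(\lambda^{[N,2m]}\bigr).
\]
Since union adds column lengths, we have
\[
 (\mu\cup\tilde\mu)^{[N+M,m]}=\mu^{[N,m]}+\tilde\mu^{[M,m]},
\]
and likewise for $\nu$ and $\lambda$. The proposition follows from Lemma~\ref{lem.semigroup}, applied to the connected groups with Lie algebras $\mathfrak h_m\oplus\mathfrak h_m\subset\mathfrak h_{2m}$. \qed

\section{Proof of Theorem~\ref{thm.CD}}
\label{app.CD}

Throughout this appendix, $\g$ is of type $C$ or $D$.

\subsection{Preliminaries}

The vector representation $V=V_{\epsilon_1}$ is self-dual and minuscule. The next lemma will be used to satisfy condition~\eqref{eq.tau}.

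\begin{lemma}
\label{lem.casimir}
Let $\kappa$ be a partition such that $V_{\kappa+\epsilon_1}\subset V_\rho\otimes V_\rho$. Then there is a weight $x\neq\epsilon_1$ of $V$ such that $V_{\rho+x}\subset V_\rho\otimes V$ and $V_\kappa\subset V_{\rho+x}\otimes V_\rho$.
\end{lemma}

\begin{proof}
The module $V^*_{\kappa+\epsilon_1}$ is the Cartan component of $V\otimes V_\kappa^*$. Hence there is a nonzero invariant
\[
 T\in V\otimes V_\kappa^*\otimes V_\rho\otimes V_\rho
\]
that lies in the Cartan component of the first two factors. Number the factors $0,1,2,3$. Let $(y_a)$ and $(y^a)$ be dual bases of $\g$ for the invariant form, and let $\Omega_j=\sum_a y_a\otimes y^a$ act on the factors $0$ and $j$. On the Cartan component of $V\otimes V_\eta$, this operator is the scalar $(\epsilon_1,\eta)\geqslant0$. On the other hand, invariance of $T$ gives
\[
 (\Omega_1+\Omega_2+\Omega_3)\,T=-(\epsilon_1,\epsilon_1+2\rho)\,T,
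\]
and this scalar is negative. So for $j=2$ or $j=3$, the tensor $T$ has a nonzero projection to a component $V_{\rho+x}$ of the factors $0$ and $j$ with $x\neq\epsilon_1$. This projection is an invariant in $V_{\rho+x}\otimes V^*_\kappa\otimes V_\rho$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.CD}}

We use induction on $n$. Say that a partition \defn{occurs in rank $m$} if its module is contained in the tensor square of $V_{\rho^{(m)}}$ for $\g^{(m)}$. Recall that the deficits of $\lambda_{>k}$ in rank $n-k$ are the numbers $d_j-d_k$ for $j>k$.

\smallskip
\noindent\textbf{Base.}
The types $C_1=A_1$, $D_2=A_1\times A_1$ and $D_3=A_3$ are covered by Theorem~\ref{thm.BZ}.

\smallskip
\noindent\textbf{Induction step.}
Let $n\geqslant2$ in type $C$ and $n\geqslant4$ in type $D$. As $V_\rho$ is self-dual, we may assume that $\lambda\neq0$.

\case{1} Suppose that $d_1\leqslant1$. Let $L$ be the Levi subalgebra at the node $k=1$.

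\case{1.1} If $d_1=0$, then $\lambda_{>1}$ is admissible, so it occurs in rank $n-1$. Since $\lambda_1=2\rho_1$, we conclude by~\eqref{eq.face}.

\case{1.2} If $d_1=1$, then $|\lambda_{>1}|$ is odd, and so $\lambda_2>0$. Let $p$ be the largest index with $\lambda_p=\lambda_2$. Let $\kappa$ be obtained from $\lambda_{>1}$ by lowering $\lambda_p$ by one. It is a partition of even size. Its deficits are $d_j-1$ for $2\leqslant j<p$ and $d_j$ for $j\geqslant p$. For $2\leqslant j<p$, the equality case of~\eqref{eq.slope} gives $2d_j=d_{j-1}+d_{j+1}+2\geqslant2$. Hence $\kappa$ is admissible and occurs in rank $n-1$.

As $V$ is minuscule, $V_{\lambda_{>1}}\subset V_\kappa\otimes V$ for $\g^{(n-1)}$. Take $\gamma=\epsilon_2$, so that $V^L_\gamma$ is the vector representation of $\g^{(n-1)}$. Using $\lambda_1=2\rho_1-1$, we obtain
\[
 V^L_\lambda\subset V^L_\rho\otimes V^L_\gamma\otimes V^L_{\rho-\omega_1}.
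\]
Every weight $\tau$ of $V^L_\gamma$ has $\tau_1=0$ and $\tau_2\leqslant1$, so it satisfies~\eqref{eq.tau}. Theorem~\ref{thm.levi} applies.

\case{2} Suppose that $d_1\geqslant2$ and $d_j\geqslant d_2$ for all $j\geqslant2$. By~\eqref{eq.slope} we have $\delta_2\geqslant0$, so $d_j\geqslant d_1$ for all $j$. In each subcase we apply Corollary~\ref{cor.insert} to an admissible partition $\kappa$ of smaller rank.

\case{2.1} If $\lambda_1$ is even, take $\zeta=(\lambda_1)$, $\beta=(\lambda_1/2)$ and $\kappa=\lambda_{>1}$. The deficits of $\kappa$ are $d_j-d_1\geqslant0$.

\case{2.2} Suppose that $\lambda_1$ is odd and $\lambda_2$ is even. Then $\lambda_2>0$, because $|\lambda|$ is even. Take $\zeta=(\lambda_2)$, $\beta=(\lambda_2/2)$ and $\kappa=(\lambda_1,\lambda_3,\ldots,\lambda_n)$. The first deficit of $\kappa$ is $d_1-2\geqslant0$. The others are
\[
 d_j-\delta_2-2\geqslant d_2-\delta_2-2=d_1-2\geqslant0\qquad(j\geqslant3).
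\]

\case{2.3} If $\lambda_1$ and $\lambda_2$ are both odd, take
\[
 \zeta=(\lambda_1,\lambda_2),\qquad \beta=\Bigl(\frac{\lambda_1+1}2,\frac{\lambda_2-1}2\Bigr),\qquad \kappa=\lambda_{>2}.
\]
Then $\beta_1>\beta_2$ and $\zeta=2\beta-\alpha_1$, so $U_\zeta\subset U_\beta\otimes U_\beta$ for $\gl_2$. Since $d_1$ is odd, it is at least $3$, which gives $\beta_1\leqslant\rho_1-1=\rho_2$. The deficits of $\kappa$ are $d_j-d_2\geqslant0$.

\case{3} Suppose that $d_1\geqslant2$ and $d_j<d_2$ for some $j\geqslant3$. Let $t=\min_{j\geqslant2}d_j$, and let $k\geqslant3$ be the largest index with $d_k=t$. Lemma~\ref{lem.thin} and~\eqref{eq.slope} give
\begin{equation}
\label{eq.bounds}
 \delta_2\leqslant k-2,\qquad \delta_1\leqslant k,\qquad t<\delta_1+\delta_2\leqslant2k-2 .
\end{equation}
In type $D$ we have $k\neq n-1$, since $d_n=d_{n-1}-\lambda_n$.

\case{3.1} Suppose that $\g$ is of type $C$, or of type $D$ with $k\leqslant n-2$. Then $\omega_k=1^k$ and $L=\gl_k\oplus\g^{(n-k)}$.

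We first treat the factor $\gl_k$. Write $t=2s+e$ with $e\in\{0,1\}$, and set
\[
 \beta=\rho_{\leqslant k},\qquad \pi=(2^s,1^e,0^{k-s-e}),\qquad \gamma^+=(1^{k-s-e},0^e,(-1)^s).
\]
These make sense by~\eqref{eq.bounds}. The $j$-th partial sum of $\pi$ is $\min(2j,t)$. This is at most $d_j$, because $d_1\geqslant2$ and $d_j\geqslant t$ for $j\geqslant2$. Equality holds for $j=k$. Hence $\lambda_{\leqslant k}+\pi\trianglelefteq2\beta$, and Theorem~\ref{thm.BZ} yields
\[
 U_{\lambda_{\leqslant k}}\subset U_{\lambda_{\leqslant k}+\pi}\otimes U_\pi^*
 \subset U_\beta\otimes U_\beta\otimes U^*_\pi
 \cong U_\beta\otimes U_{\gamma^+}\otimes U_{\beta-1^k}.
\]
So there is a weight $\tau^+$ of $U_{\gamma^+}$ with
\[
 U_{\beta+\tau^+}\subset U_\beta\otimes U_{\gamma^+}\qquad\text{and}\qquad U_{\lambda_{\leqslant k}}\subset U_{\beta+\tau^+}\otimes U_{\beta-1^k}.
\]
All coordinates of $\tau^+$ are at least $-1$. We now turn to the factor $\g^{(n-k)}$.

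\case{3.1.1} If $t$ is even, then $\lambda_{>k}$ is admissible and occurs in rank $n-k$. Extend $\gamma^+$ and $\tau^+$ by zeros to weights $\gamma$ and $\tau$ of $\g$. Then $\gamma$ is an $L$-dominant conjugate of $\omega_k$, and $\tau$ satisfies~\eqref{eq.tau}. The term of Theorem~\ref{thm.levi} indexed by $\tau$ is positive.

\case{3.1.2} If $t$ is odd, then $k<n$, since $d_n$ is even. The partition $\lambda_{>k}+(1,0,\ldots,0)$ has even size. Its deficits $d_j-t-1$ for $j>k$ are nonnegative, by the maximality of $k$. So it occurs in rank $n-k$.

Apply Lemma~\ref{lem.casimir} to $\g^{(n-k)}$ and $\kappa=\lambda_{>k}$. It produces a weight $x$ of the vector representation whose first coordinate is at most $0$. Take the concatenations
\[
 \gamma=(\gamma^+,1,0,\ldots,0),\qquad \tau=(\tau^+,x).
\]
The weight $\gamma$ has exactly $k$ nonzero coordinates, so it is an $L$-dominant conjugate of $\omega_k$. Moreover, $\langle\tau,\alpha_k^\vee\rangle=\tau^+_k-x_1\geqslant-1$. The term of Theorem~\ref{thm.levi} indexed by $\tau$ is again positive.

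\case{3.2} Suppose that $\g$ is of type $D$ and $k=n$. Then $t=d_n$ is even.

\case{3.2.1} If $t\leqslant n$, then $\min(j,t)\leqslant d_j$ for all $j$, with equality for $j=n$. Thus $\lambda+1^t\trianglelefteq2\rho$. We conclude by Theorem~\ref{thm.BZ} and Corollary~\ref{cor.spin} with $\beta=\rho$.

\case{3.2.2} Suppose that $t>n$ and $\lambda_1$ is even. By~\eqref{eq.bounds}, we have $d_1\leqslant n<t\leqslant d_j$ for all $j\geqslant2$. The argument of Case 2.1 applies.

\case{3.2.3} Suppose that $t>n$ and $\lambda_1$ is odd. Then $\delta_1$ is odd and at least $3$. Put
\[
 a=\frac{\lambda_1+1}2,\qquad r=t-\delta_1+1,\qquad \zeta=\lambda+1^r,\qquad \beta=\rho^{(n-1)}\cup(a).
\]
We have $1\leqslant a\leqslant n-2$. The integer $r$ is even, and $2\leqslant r\leqslant\delta_2\leqslant n-2$ by~\eqref{eq.bounds}. In particular $\zeta_1=2a$. For $j\geqslant2$,
\[
 \sum_{i=2}^j(2\rho_i-\zeta_i)=d_j-\delta_1-\bigl(\min(j,r)-1\bigr)\geqslant t-\delta_1-(r-1)=0,
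\]
with equality for $j=n$. Hence $\zeta_{>1}\trianglelefteq2\rho^{(n-1)}$. By Theorem~\ref{thm.BZ}, the module $U_{\zeta_{>1}}$ occurs in the tensor square of $U_{\rho^{(n-1)}}$.

Take the union with the $GL_1$-triple $(a,a;2a)$ by Proposition~\ref{prop.union}. This gives $U_\zeta\subset U_\beta\otimes U_\beta$. Since $\beta_{n-1}=1$ and $\beta_n=0$, Corollary~\ref{cor.spin} shows that $V_\lambda\subset V_\beta\otimes V_\beta$. Finally, $\rho-\beta=\omega_p$ with $p=n-1-a\leqslant n-2$, and $V_{\omega_p}$ is self-dual. Adding the triple $(\omega_p,\omega_p;0)$ by Lemma~\ref{lem.semigroup} yields $V_\lambda\subset V_\rho\otimes V_\rho$.

\smallskip
These cases exhaust all admissible partitions, and the proof is complete. \qed

\end{document}
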